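\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand\Q{{\mathbb Q}}
\newcommand\Z{{\mathbb Z}}
\newcommand\C{{\mathbb C}}
\newcommand\OO{{\mathcal O}}
\newcommand\BB{{\mathcal B}}
\newcommand\DD{{\mathcal D}}
\newcommand\HH{{\mathcal H}}
\newcommand\TT{{\mathcal T}}
\newcommand\norm{{\mathcal N}}
\newcommand\ga{{\mathfrak a}}
\newcommand\gb{{\mathfrak b}}
\newcommand\gp{{\mathfrak p}}
\newcommand\gP{{\mathfrak P}}
\newcommand\gq{{\mathfrak q}}
\newcommand\gr{{\mathfrak r}}
\newcommand\gs{{\mathfrak s}}
\newcommand\gu{{\mathfrak u}}
\newcommand\gv{{\mathfrak v}}
\DeclareMathOperator{\ord}{ord}

\title{Number Fields in Fibers over Short Intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
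\maketitle

\begin{abstract}
Let $t$ be a rational function of degree at least $2$ on a curve over a number field $K$ of degree $d$. Adjoin to $K$ one point from each fiber $t^{-1}(\tau)$, where $\tau$ runs through the integers of $K$ in a box of radius $B$. We find the order of magnitude of the logarithm of the degree of this field, for every cover and uniformly in the center of the box. It is $B^d$, except for Kummer covers, where it grows from $B^d/\log B$ to $B^d$ as the box leaves the origin. The case $K=\Q$, $\tau=1,\dots,N$ gives Schinzel's conjecture and the Weak Diversity Conjecture of Bilu and Luca.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

\textit{All curves below are smooth, projective and geometrically irreducible.}

\bigskip

Fix a number field $K$ of degree $d$, a curve $X$ over $K$ and a function $t\in K(X)$ of degree $n\ge2$. Choose $P_\tau\in t^{-1}(\tau)$ for each $\tau\in\OO_K$. By Hilbert's Irreducibility Theorem, most of the fields $K(P_\tau)$ have degree $n$ over $K$. We study how independent they are of one another.

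Write $\|\gamma\|$ for the largest absolute value of a conjugate of $\gamma$. For $x\in\OO_K$ and $B\ge2$ put
$$
\BB(x,B)=\{\tau\in\OO_K:\|\tau-x\|\le B\},\qquad
\DD(x,B)=\bigl[K(P_\tau:\tau\in\BB(x,B)):K\bigr].
$$
Trivially $\log\DD(x,B)\ll B^d$. The basic lower bound is due to Dvornicich and Zannier~\cite{DZ94} for $K=\Q$ and to Bilu~\cite{Bi16} in general.

\begin{theorem}[Dvornicich--Zannier, Bilu]
For large $B$ one has $\log\DD(0,B)\gg B^d/\log B$.
\end{theorem}

Call $t$ a \textsl{Kummer cover} if its finite critical values belong to $K$ and $\bar K(X)/\bar K(t)$ is an abelian extension. For such covers the bound is sharp. Schinzel conjectured (see \cite{DZ94,DZ95,BL16}) that for every other cover over $\Q$
\begin{equation}\label{eschinzel}
\log[\Q(P_1,\dots,P_N):\Q]\gg N .
\end{equation}
Dvornicich and Zannier proved~\eqref{eschinzel} when some critical value has degree $2$ or $3$~\cite{DZ94}, and for certain monodromy groups when all critical values are rational~\cite{DZ95}. The restriction on the degree comes from the problem of square-free values of polynomials; for the recent treatment of quartics see~\cite{OA26}. Hasson and Obus~\cite{HO17} deduced~\eqref{eschinzel} from the $abc$-conjecture when some critical value is irrational.

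In all these results the box stays near the origin. We determine the growth of $\DD(x,B)$ for all covers and all boxes. Put
$$
\Lambda=\sum_{v:K\hookrightarrow\C}\log\max\Bigl\{1,\frac{|v(x)|}{B}\Bigr\},\qquad
\lambda(x,B)=\min\Bigl\{1,\frac{1+\Lambda}{\log B}\Bigr\}.
$$

\begin{theorem}\label{tmain}
There is $B_0=B_0(K,X,t)$ such that for all $B\ge B_0$, all $x\in\OO_K$ and all choices of the points $P_\tau$
$$
\log\DD(x,B)\asymp
\begin{cases}
B^d&\text{if $t$ is not a Kummer cover},\\
\lambda(x,B)\,B^d&\text{if $t$ is a Kummer cover}.
\end{cases}
$$
The implied constants depend only on $K$, $X$ and $t$.
\end{theorem}

Neither $B_0$ nor the constants depend on $x$, so the box may be arbitrarily small compared with its distance from the origin. Schinzel's conjecture is the case $K=\Q$, $x=B+1$. The theorem also shows that the exception in his conjecture is caused by the position of the interval: once $\|x\|\ge B^{1+\varepsilon}$, every cover has $\log\DD(x,B)\gg_\varepsilon B^d$.

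Bilu and Luca~\cite{BL16} conjectured that there are always $\gg N$ distinct fields among $\Q(P_1),\dots,\Q(P_N)$, and obtained $N/(\log N)^{1-\eta}$. This Weak Diversity Conjecture was known for Kummer covers~\cite{BL16a}, for functions with at least three poles~\cite{CZ03}, and under the $abc$-conjecture~\cite{HO17}. It too holds in every box.

\begin{theorem}\label{tweak}
For $B\ge B_0(K,X,t)$ and all $x\in\OO_K$, the number of distinct fields $K(P_\tau)$ with $\tau\in\BB(x,B)$ is at least $cB^d$, where $c=c(K,X,t)>0$.
\end{theorem}

Both results rest on a version of Sylvester's theorem that controls the exponent of the large prime and applies to a positive proportion of the terms.

\begin{theorem}\label{tsyl}
Let $\alpha\in\bar K$ and $\ell\ge2$. There are $\kappa,c,B_0>0$, depending only on $K,\alpha,\ell$, with the following property. For $B\ge B_0$ and $x\in\OO_K$, the number of $\tau\in\BB(x,B)\smallsetminus\{\alpha\}$ for which some prime $\gP$ of $K(\alpha)$ satisfies
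$$
\norm\gP>\kappa B^d,\qquad \ell\nmid\ord_\gP(\tau-\alpha)
$$
is at least $cB^d$ if $\alpha\notin K$, and at least $c\lambda(x,B)B^d$ if $\alpha\in K$.
\end{theorem}

Here is its simplest instance.

\begin{corollary}\label{cerdos}
Let $\varepsilon>0$, $k\ge k_0(\varepsilon)$ and $m\ge k^{1+\varepsilon}$. If a product of $s$ distinct integers among $m+1,\dots,m+k$ equals $by^2$, where $b$ has no prime factor above $k$, then $s\le(1-c)k$, with $c=c(\varepsilon)>0$.
\end{corollary}

Indeed, take $K=\Q$, $\alpha=0$, $\ell=2$, $B=\lfloor(k-1)/2\rfloor$ and $x=m+B+1$. The primes in $(\kappa B,k]$ divide $O(k/\log k)$ terms, and a prime above $k$ divides at most one. For $m>k^2$, Erd\H os~\cite{Er55} proved $k-s\gg k/\log k$, and Shorey and Balasubramanian--Shorey reached $k\log\log k/\log k$; see~\cite{BS93}. Powers in products of terms of a progression are also the subject of the recent preprints \cite{Pr26,AP26}, with which this corollary may overlap.

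\medskip

The proofs use neither the $abc$-conjecture nor Vojta's height inequality. An argument of Chebyshev and Erd\H os reduces Theorem~\ref{tsyl} to showing that $\tau-\alpha$ is rarely of the form $ab^\ell$ with $a$ smooth and of norm at most slightly above $B^d$. The number of such $a$ barely exceeds the number of $\tau$, so any power saving suffices.

When $\|x\|$ is bounded by a power of $B$, we obtain the saving by letting $a$ run through very short segments. This is a form of the determinant method of Bombieri and Pila~\cite{BP89}; its use for power-free values, after factorization in a number field, is due to Heath-Brown~\cite{HB12} and Reuss~\cite{Re15}. For $\alpha\in K$ we use divided differences, as is customary for integer points near curves~\cite{FT96}.

For remote boxes these estimates give nothing. There we regard the numbers $a$ as edges of a graph, following Erd\H os and Selfridge~\cite{ES75}, and exclude short cycles by Runge's method. (Compare \cite[Section~4]{MSSX26} for square products of rational integers.) Finally, non-abelian covers with rational critical values are handled by commutators of inertia groups.

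Sections~\ref{sprel} and~\ref{sdet} contain auxiliary material. Theorem~\ref{tsyl} is proved in Section~\ref{sprimes}, and Theorems~\ref{tmain} and~\ref{tweak} in Section~\ref{sfields}.

\section{Preliminaries}\label{sprel}

We write $\BB=\BB(x,B)$ and, from now on, $N=B^d$; thus $|\BB|\asymp N$. The absolute norm is denoted by $\norm$. The number $B$ is always large. Implied constants, the terms $o(\cdot)$ and the meaning of ``large'' depend on the fixed data ($K,X,t$ or $K,\alpha,\ell$), and \textsl{never on $x$}.

\begin{lemma}\label{lcount}
\begin{enumerate}
\item A residue class modulo a non-zero ideal $\ga$ of $\OO_K$ contains $O(1+N/\norm\ga)$ elements of $\BB$. If $\norm\ga\le N$, it contains
$|\BB|/\norm\ga+O\bigl((N/\norm\ga)^{1-1/d}\bigr)$ of them.
\item Given $z_v\in\C$ and $r_v=r_{\bar v}>0$, there are $O(1+\prod_vr_v)$ elements $w\in\OO_K$ with $|v(w)-z_v|\le r_v$ for all embeddings $v$ of $K$.
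\item Fix a number field $L$ and a non-zero $\Q$-linear map $\phi:L\to\C$. For $A\ge1$, the number of $a\in\OO_L$ with $\|a\|\le A$ and with $\phi(a)$ in a given disc of radius $r$ is $O\bigl(A^{[L:\Q]-1}(1+r)\bigr)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ideal $\ga$ has a $\Z$-basis of size $O((\norm\ga)^{1/d})$, see \cite[Lemma~3.2]{Bi16}; counting translates of the fundamental domain gives~(1). In~(2), multiplication by a unit makes all the $r_v$ comparable. In~(3), fix all coordinates of $a$ in an integral basis, except one on which $\phi$ depends.
\end{proof}

We also use the following estimates for the primes $\gP$ of a fixed number field, where $0<u<1$ is fixed:
\begin{equation}\label{emertens}
\begin{gathered}
\sum_{\norm\gP\le y}\frac{\log\norm\gP}{\norm\gP}=\log y+O(1),\qquad
\sum_{y^u<\norm\gP\le y}\frac1{\norm\gP}=\log\frac1u+o(1),\\
\sum_{\norm\gP\le y}\Bigl(\frac y{\norm\gP}\Bigr)^{1-1/d}\ll\frac y{\log y}.
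\end{gathered}
\end{equation}

\section{A Determinant Lemma}\label{sdet}

If integral vectors follow a slowly varying direction closely enough, then their slopes are values of a rational function of bounded degree.

\begin{lemma}\label{ldet}
For every $C\ge1$ there exist an integer $k$ and $\eta_0>0$, depending only on $C$ and $d$, such that the following holds for large $R$. Let $\HH\subset\Z\cap[0,R^{\eta_0}]$, and let $w(h)=(w_1(h),w_2(h))\in\OO_K^2$ for $h\in\HH$. Suppose that for every embedding $v$ of $K$
$$
v(w(h))=y_{v,h}F_v(h)+O(\theta_vU_v)\qquad(h\in\HH),
$$
where $y_{v,h}=O(1)$ are scalars, $F_v:\{|z|\le R\}\to\C^2$ is holomorphic and $O(U_v)$, and
$$
R^{-C}\ll\theta_v\le1,\qquad \prod_v\theta_vU_v^2\ll R^{-1/2}.
$$
Then there are $P,Q\in K[Z]$ of degree less than $k$, not both zero, such that $P(h)w_1(h)+Q(h)w_2(h)=0$ for all $h\in\HH$.
\end{lemma}

\begin{proof}
Put $m=\lceil2C\rceil$, $k=\lceil2Cmd\rceil+4$, $\eta_0=1/(2dk^2)$ and $H=R^{\eta_0}$. We must show that the vectors
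$$
W(h)=\bigl(h^jw_i(h)\bigr)_{0\le j<k,\ i=1,2}\in\OO_K^{2k}
$$
do not span $K^{2k}$. Let $\Theta\in\OO_K$ be the determinant of any $2k$ of them.

Fix $v$, and let $F^*$ consist of the terms of degree less than $m$ in the Taylor series of $F_v$. On $[0,H]$ Cauchy's estimate gives $F_v-F^*\ll U_v(H/R)^m\ll\theta_vU_v$. Hence
$$
v(W(h))=y_{v,h}\bigl(h^jF_i^*(h)\bigr)_{j,i}+O(\theta_vU_vH^k).
$$
The main terms are $O(U_vH^k)$. They are multiples of values of one polynomial map of degree less than $k+m$, so they lie in a subspace of dimension at most $k+m$. When $v(\Theta)$ is expanded by multilinearity, every non-zero term therefore contains at least $k-m$ error rows. Thus $v(\Theta)\ll(U_vH^k)^{2k}\theta_v^{k-m}$, and
$$
|\norm\Theta|\ll H^{2dk^2}R^{-k/2+Cmd}\le R^{-1}.
$$
For large $R$ this forces $\Theta=0$.
\end{proof}

\section{Large Primes in a Box}\label{sprimes}

In this section we prove Theorem~\ref{tsyl}. Put
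$$
L=K(\alpha),\qquad e=[L:K],\qquad C=10de\ell+2.
$$
Fix a positive integer $D$ with $D\alpha\in\OO_L$, and set $\xi_\tau=D(\tau-\alpha)$. The value $\tau=\alpha$ is omitted from all sums and counts. We factor
$$
\xi_\tau\OO_L=\ga_\tau\gb_\tau^\ell,
$$
with $\ga_\tau$ free of $\ell$-th powers. The theorem follows from three propositions, one for each range of $x$.

\begin{proposition}[central boxes]\label{pcentral}
Let $\alpha\in K$ and $\Lambda\le\frac1{10}\log B$. Let $\gr_\tau$ be the product of the primes dividing $\xi_\tau$ exactly once. Then
\begin{align}
\sum_{\tau\in\BB}\log\norm\gr_\tau&=|\BB|(\log N+\Lambda)+O(N),\label{erad}\\
\sum_{\tau\in\BB}\ \sum_{\gp\mid\xi_\tau,\ \norm\gp>\kappa N}\log\norm\gp&=|\BB|\Bigl(\Lambda+\log\frac1\kappa\Bigr)+O(N),\label emass
\end{align}
uniformly for $1/N\le\kappa\le1$. Moreover, for at least $0.57|\BB|$ elements $\tau\in\BB$ the ideal $\gr_\tau$ has a prime factor of norm greater than $N^{1/2}$.
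\end{proposition}

\begin{proposition}[boxes at polynomial distance]\label{pmiddle}
Let $\|x\|\le B^C$, and assume that $e\ge2$ or $\|x\|\ge B^{1+1/(10d)}$. There is $\delta=\delta(d,e,\ell)>0$ such that only $o(N)$ elements $\tau\in\BB$ satisfy $\norm\ga_\tau\le N^{1+\delta}$.
\end{proposition}

\begin{proposition}[remote boxes]\label{premote}
Let $\|x\|\ge B^C$. There are only $O(N^{99/100})$ elements $\tau\in\BB$ such that $\norm\ga_\tau\le N^{5/4}$ and every prime factor of $\ga_\tau$ has norm at most $N^{9/10}$.
\end{proposition}

\subsection{Proof of Theorem~\ref{tsyl}}

Suppose first that $\alpha\in K$ and $\Lambda\le\frac1{10}\log B$. Fix $\kappa$ so small that the double sum in Proposition~\ref{pcentral} is at least $|\BB|(1+\Lambda)$. Since $|\norm\xi_\tau|\ll N^{11/10}$, each $\tau$ contributes $O(\log N)$ to this sum, and a prime of norm above $\kappa N$ divides $\xi_\tau$ at most once. This gives $\gg N(1+\Lambda)/\log B$ suitable $\tau$.

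In all other cases $e\ge2$ or $\|x\|\ge B^{1+1/(10d)}$. Let $\gs_\tau$ be the part of $\ga_\tau$ supported on the primes of norm at most $N$. It suffices to show that $\ga_\tau\ne\gs_\tau$ for $\gg N$ elements $\tau\in\BB$.

Let $\gP$ be a prime of $L$ above the prime $\gp$ of $K$. With finitely many exceptions, $\gP$ is prime to $D$ and unramified over $K$, and $\alpha$ generates its residue field over that of $\gp$. If such a prime divides some $\xi_\tau$, then
\begin{equation}\label{edegone}
\norm\gP=\norm\gp,
\end{equation}
and the condition $\gP^j\mid\xi_\tau$ places $\tau$ in one class modulo $\gp^j$. Each exceptional prime contributes $O(1)$ to $\log\norm\gs_\tau$, because its exponent is less than $\ell$. By Lemma~\ref{lcount}(1) and~\eqref{emertens},
\begin{align*}
\sum_{\tau\in\BB}\log\norm\gs_\tau
&\le\sum_{\norm\gP\le N}\log\norm\gP\left(\frac{|\BB|}{\norm\gP}+O\Bigl(\Bigl(\frac N{\norm\gP}\Bigr)^{1-1/d}+\frac N{(\norm\gP)^2}\Bigr)\right)+O(N)\\
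&=|\BB|\log N+O(N).
\end{align*}
Consequently, for each fixed $u>0$,
\begin{equation}\label{emarkov}
\bigl|\{\tau\in\BB:\norm\gs_\tau\le N^{1+u}\}\bigr|\ge\Bigl(\frac u{1+u}-o(1)\Bigr)|\BB|.
\end{equation}

If $\|x\|\le B^C$, take $u=\delta$. By Proposition~\ref{pmiddle}, only $o(N)$ of the elements counted in~\eqref{emarkov} have $\ga_\tau=\gs_\tau$.

If $\|x\|\ge B^C$, take $u=1/4$. At most $(\log\frac{10}9+o(1))|\BB|$ of the $\xi_\tau$ have a prime factor with norm in $(N^{9/10},N]$. As $\frac15-\log\frac{10}9>0.09$, at least $0.09|\BB|$ of the elements counted in~\eqref{emarkov} have no such factor. By Proposition~\ref{premote}, only $o(N)$ of these have $\ga_\tau=\gs_\tau$. \qed

\subsection{Proof of Proposition~\ref{pcentral}}

For an embedding $v$ of $K$ put
$$
Y_v=\max\{B,|v(x)|\}.
$$
Then $\log\prod_vY_v=\log N+\Lambda$ and $v(\xi_\tau)\ll Y_v$; in particular $|\norm\xi_\tau|\ll N^{11/10}$. If $|v(x)|\ge3B$, then $|v(\xi_\tau)|\asymp Y_v$. Otherwise, by Lemma~\ref{lcount}(3), the inequality $|v(\xi_\tau)|\le2^{-j}B$ holds for $O(2^{-j}N+B^{d-1})$ elements $\tau$. It can hold only for $j\ll\log B$, because $|\norm\xi_\tau|\ge1$. Summing over $j$, we obtain
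\begin{equation}\label{etotal}
\sum_{\tau\in\BB}\log|\norm\xi_\tau|=|\BB|(\log N+\Lambda)+O(N).
\end{equation}
The primes dividing $\xi_\tau$ more than once contribute to this sum
$$
\ll\sum_{j\ge2}\ \sum_{\norm\gp^j\ll N^{11/10}}\Bigl(1+\frac N{\norm\gp^j}\Bigr)\log\norm\gp\ll N,
$$
which proves~\eqref{erad}.

For $\gp\nmid D$ the condition $\gp\mid\xi_\tau$ defines exactly one class modulo $\gp$. Hence Lemma~\ref{lcount}(1) and~\eqref{emertens} give
$$
\sum_{\tau\in\BB}\ \sum_{\gp\mid\xi_\tau,\ \norm\gp\le\kappa N}\log\norm\gp=|\BB|\log(\kappa N)+O(N).
$$
Subtracting this and the contribution of the repeated primes from~\eqref{etotal}, we obtain the second formula.

Finally, $\xi_\tau$ has at most one prime factor with norm in $(N^{0.56},N]$, counted with multiplicity. So the number of $\tau$ for which it has one is $(\log\frac{25}{14}+o(1))|\BB|$, and $\log\frac{25}{14}>0.579$. \qed

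\subsection{Proof of Proposition~\ref{pmiddle}}

We shall choose a small $\eta>0$, and then $\delta>0$ small in terms of $\eta$. Put $T=\lceil B^\eta\rceil$. The constants in the exponents of $T^{O(1)}$ and $B^{O(\delta)}$ depend only on $d,e,\ell$. The letter $v$ denotes an embedding of $K$, and $\sigma\mid v$ means that $\sigma$ is an embedding of $L$ extending $v$. We keep the notation $Y_v$.

\subsubsection*{Reductions}

Let $\norm\ga_\tau\le N^{1+\delta}$. Multiplying $\gb_\tau$ by an integral ideal from a fixed finite set makes it principal. So, after replacing $D$ by a fixed multiple, we may write
\begin{equation}\label{eab}
\xi_\tau=ab^\ell,\qquad a,b\in\OO_L,\qquad|\norm a|\ll N^{1+\delta}.
\end{equation}
Multiplying $b$ by a unit, we arrange that $|\sigma(a)|\asymp A$ for all $\sigma$, where $A$ is a power of $2$ and $1\le A\ll B^{(1+\delta)/e}$.

By Lemma~\ref{lcount}(3), discarding $O(NB^{-\delta})$ elements $\tau$, we may assume that
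\begin{equation}\label{enotsmall}
B^{-\delta}Y_v\le|\sigma(\xi_\tau)|\ll Y_v\qquad(\sigma\mid v).
\end{equation}
(There is nothing to discard at those $v$ with $|v(x)|\ge3B$.) There are $O(\log B)$ values of $A$. We fix one, and show that the number of solutions of~\eqref{eab} is smaller than $N$ by a fixed power of $B$. Put
$$
U_v=(Y_v/A)^{1/\ell},
$$
so that $\sigma(b)\ll U_v$ for $\sigma\mid v$. Call $a$ \textsl{relevant} if it occurs in a solution.

Partition $\OO_L$ into \textsl{segments} $\{a_0+h:h=0,1,\dots,T-1\}$. We use segments only when $A\ge B^{1/(2e)}$, so that $T=o(A)$ for small $\eta$. Then $O(A^{de}/T)$ segments contain a relevant element. For each of them we fix branches of the functions $(\sigma(a_0)+z)^{-1/\ell}$ on a disc $|z|\le R$, where $R\asymp A$.

\subsubsection*{The case $e\ge2$}

Put $\theta_v=B^\delta/Y_v$. By~\eqref{enotsmall} we have $\sigma(\xi_\tau)=v(D\tau)(1+O(\theta_v))$ for $\sigma\mid v$. Hence
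\begin{equation}\label{edirection}
\sigma(b)=\zeta_\sigma\,v(D\tau)^{1/\ell}\sigma(a)^{-1/\ell}+O(\theta_vU_v),\qquad\zeta_\sigma^\ell=1.
\end{equation}
We call $(\zeta_\sigma)$ the \textsl{type} of the solution; there are $O(1)$ types. Since $\ell\ge2$ and $Y_v\gg A$,
\begin{equation}\label{egain}
\prod_v\theta_vU_v^2\ll(B^\delta/A)^d.
\end{equation}
Fix a $K$-basis of $L$ in which all elements of $\OO_L$ have coordinates in $\OO_K$, and let $w_1,\dots,w_e$ be the coordinates of $b$. Each $v(w_i)$ is a fixed linear combination of the $\sigma(b)$ with $\sigma\mid v$.

\paragraph{Step 1. Each $a$ occurs in $O(B^{O(\delta)})$ solutions.}
Fix one solution $b$, and let $b'$ be any solution with the same $a$ and the same type. By~\eqref{edirection},
$v(w_iw'_j-w_jw'_i)\ll\theta_vU_v^2$.
By~\eqref{egain} and Lemma~\ref{lcount}(2), these minors can take $O(B^{O(\delta)})$ systems of values. Each system confines $b'$ to a line $b''+Kb$.

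Let $\phi:L\to K$ be $K$-linear with $\phi(1)=0$ and $\phi(\alpha)=1$. Then $b'=b''+yb$ satisfies $\phi\bigl(a(b''+yb)^\ell\bigr)=-D$. This is an equation of degree $\ell$ in $y$, with leading coefficient $\phi(ab^\ell)=-D\ne0$. So each line carries at most $\ell$ solutions.

If $A\le B^{1/(2e)}$, there are $O(N^{1/2})$ possible $a$, and we are done. From now on $A\ge B^{1/(2e)}$.

\paragraph{Step 2. On a rich segment, $\tau$ is a rational function of $h$.}
Consider a segment with more than $T^{1/2}$ relevant elements $a_0+h$, and choose a solution $(\tau_h,b_h)$ for each. For a set $\HH$ of $\gg T^{1/2}$ values of $h$ the type is the same, and so is the index of some non-zero coordinate; say $w_1\ne0$.

Assume $\delta\le1/(4e)$. Then~\eqref{egain} is $O(R^{-1/2})$, and $\theta_v\ge B^{-C}\gg R^{-2eC}$. By~\eqref{edirection}, Lemma~\ref{ldet} applies for small $\eta$ to each pair $(w_1,w_i)$, with $y_{v,h}=(v(D\tau_h)/Y_v)^{1/\ell}$. In the resulting relation $Pw_1+Qw_i=0$ we have $Q\ne0$, because $w_1\ne0$ and $\HH$ is large. Removing $O(1)$ elements from $\HH$, we obtain $r\in L(Z)$ of bounded degree with
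$$
b_h\in K^\times r(h)\qquad(h\in\HH).
$$
Let $\gamma\mapsto\gamma'$ be a $K$-embedding $L\to\bar K$ other than the identity, and let $r'$ be obtained by applying it to the coefficients of $r$. Put
$$
f=\frac{a_0+Z}{a_0'+Z}\Bigl(\frac r{r'}\Bigr)^\ell,\qquad g=\frac{\alpha-\alpha'f}{1-f}.
$$
For $h\in\HH$ we have $f(h)=(\tau_h-\alpha)/(\tau_h-\alpha')\ne1$. So $g$ is a rational function of degree $\nu=O(1)$, and $g(h)=\tau_h$.

\paragraph{Step 3. The function $g$ is a polynomial.}
Consider the linear equations $p(h)=\tau_hq(h)$, for $2\nu+1$ elements $h\in\HH$, in polynomials $p,q$ of degree at most $\nu$. Their solutions form a line, spanned by the numerator and denominator of $g$ in lowest terms. By Cramer's rule $g=p/q$, where $p,q\in\OO_K[Z]$ have no common root and have coefficients of size $B^{O(1)}$.

Suppose that $q$ is not constant. For $h\in\HH$ the number $q(h)$ divides $p(h)$, hence divides the resultant of $p$ and $q$. This resultant is non-zero and of norm $B^{O(1)}$, so it has $B^{o(1)}$ ideal divisors. Each value of $|\norm q(h)|$ occurs for $O(1)$ integers $h$. Thus $|\HH|\le B^{o(1)}$, a contradiction.

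Hence $g\in K[Z]$. By Lagrange interpolation, $\Delta g\in\OO_K[Z]$ for some positive integer $\Delta\le T^{O(1)}$.

\paragraph{Step 4. Rich segments are rare.}
Suppose that $a_0\ne a_0'$. At $-a_0$ and at $-a_0'$ the order of $f$ is $\pm1$ modulo $\ell$, so $f$ has a zero or a pole at both points. Therefore $g(-a_0)$ and $g(-a_0')=g(-a_0)'$ belong to $\{\alpha,\alpha'\}$.

These two values differ. This is clear if $g(-a_0)=\alpha$. If $g(-a_0)\ne\alpha$, then $g(-a_0)=\alpha'$, while $g(-a_0)'\ne\alpha'$ by injectivity. Consequently $a_0-a_0'$ divides the non-zero algebraic integer
$$
\Delta g(-a_0)-\Delta g(-a_0')=\pm\Delta(\alpha-\alpha').
$$
Taking norms, we find that some conjugate of $a_0-a_0'$ is $O(\Delta)$. This is also true if $a_0=a_0'$.

So there are two distinct embeddings $\sigma_1,\sigma_2$ of $L$ with $\sigma_1(a)-\sigma_2(a)\ll T^{O(1)}$ for all $a$ in our segment. By Lemma~\ref{lcount}(3), all the rich segments together contain $O(A^{de-1}T^{O(1)})$ elements. The other segments contain $O(A^{de}T^{-1/2})$ relevant elements. For small $\eta$ both quantities are $O(N^{1+\delta}B^{-\eta/2})$. By Step~1 there are $O(NB^{-\eta/2+O(\delta)})$ solutions, which suffices.

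\subsubsection*{The case $e=1$}

Write $\|x\|=B^{1+s}$, where $1/(10d)\le s\le C$. This time put $\theta_v=B/Y_v$. Since $v(\xi_\tau-\xi_x)\ll B$, we have
\begin{equation}\label{enear}
v(b)=\zeta_v\,v(\xi_x)^{1/\ell}v(a)^{-1/\ell}+O(\theta_vU_v),\qquad\zeta_v^\ell=1.
\end{equation}
(When $|v(x)|\le3B$ this is trivial.) Again we call $(\zeta_v)$ the type. Note that
\begin{equation}\label{ethetau}
\theta_vU_v=\theta_v^{1-1/\ell}(B/A)^{1/\ell}\le(B/A)^{1/\ell}.
\end{equation}
By Lemma~\ref{lcount}(2), each $a$ occurs in $O(1+(B/A)^{d/\ell})$ solutions. If $A\le B^{1-\delta}$, this gives $O(N^{1-\delta/2})$ solutions in all. We may therefore assume that $A=B^{1+O(\delta)}$, and then each $a$ occurs in $O(B^{O(\delta)})$ solutions.

Suppose first that $s\le3/2$. By~\eqref{enotsmall},
$$
B^{s-O(\delta)}\ll|\norm b|^\ell\ll B^{3d/2+O(\delta)}.
$$
For small $\delta$ the ideal $\gb=b\OO_K$ thus satisfies $\norm\gb^\ell\ge B^{1/(20d)}$ and $\norm\gb\le N^{4/5}$. Given $\gb$, there are $O(1+N/\norm\gb^\ell)$ elements $\tau\in\BB$ with $\gb^\ell\mid\xi_\tau$. Summing over $\gb$ gives $O(N^{4/5}+NB^{-1/(40d)})$ values of $\tau$, which suffices.

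Now let $s>3/2$. Take $m=1$ if $s\le2+1/(2d)$, and $m=\lceil s/2\rceil$ otherwise. Put
$$
\mu=\min\{1,s-m\},\qquad\rho=\max\{0,s/2-m\}.
$$
In the first case $\mu\ge1/2$ and $d\rho\le1/4$. In the second, $\mu\ge1/(2d)$ and $\rho=0$. In both,
\begin{equation}\label{emargin}
\mu-d\rho\ge1/(4d).
\end{equation}

Consider a segment with more than $m\ell^d$ relevant elements. It has $m+1$ elements $a_0+h_0,\dots,a_0+h_m$ with solutions $b_0,\dots,b_m$ of the same type. Put
$$
\Delta=\prod_{i<j}|h_i-h_j|\le T^{m^2},\qquad
w=\Delta\sum_{i=0}^m\frac{b_i}{\prod_{j\ne i}(h_i-h_j)}\in\OO_K.
$$
An $m$-th divided difference of a function is an average of its $m$-th derivative, divided by $m!$. Therefore~\eqref{enear} gives
\begin{equation}\label{edivided}
\frac{v(w)}\Delta=\zeta_v\binom{-1/\ell}m\frac{v(\xi_x)^{1/\ell}}{v(a_0)^{m+1/\ell}}\Bigl(1+O\Bigl(\frac TA\Bigr)\Bigr)+O(\theta_vU_v).
\end{equation}
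By~\eqref{ethetau} and $U_v\le B^{s/2+O(\delta)}$, we have $\|w\|\ll\Delta B^{\rho+O(\delta)}$. So there are $O(T^{O(1)}B^{d\rho+O(\delta)})$ possible pairs $(w,\Delta)$.

Fix an embedding $v$ with $|v(x)|=\|x\|$. For it $\theta_v=B^{-s}$ and $|v(\xi_x)|\asymp Y_v$, so the total relative error in~\eqref{edivided} is
$$
\ll\omega:=T/A+B^{-s}A^m\ll TB^{-\mu+O(\delta)},
$$
which is $o(1)$ for small $\eta$ and $\delta$. Raising~\eqref{edivided} to the power $\ell$, we see that $(w,\Delta)$ determines $v(a_0)^{m\ell+1}$ up to a factor $1+O(\omega)$. Hence $v(a)$, for all $a$ in the segment, lies in one of $O(1)$ discs of radius $O(A\omega)$ determined by $(w,\Delta)$. By Lemma~\ref{lcount}(3) this allows $O(A^d\omega)$ elements $a$.

The remaining segments contain $O(A^d/T)$ relevant elements. By~\eqref{emargin}, the number of solutions is
$$
\ll NB^{O(\delta)}\bigl(T^{-1}+T^{O(1)}B^{-1/(4d)}\bigr).
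$$
We choose $\eta$ and then $\delta$ small enough, and the proposition follows. \qed

\subsection{Proof of Proposition~\ref{premote}}

\subsubsection*{A colored graph}

For each $\tau$ to be counted we can write $\ga_\tau=\gu_\tau\gv_\tau$ with both factors of norm at most $N^{9/10}$. This is clear if $\norm\ga_\tau\le N^{9/10}$. Otherwise, multiply the prime factors of $\ga_\tau$, in decreasing order of norm, until the norm reaches $N^{7/20}$. The product $\gu_\tau$ is either prime or of norm less than $N^{7/10}$, and $\norm\gv_\tau\le N^{5/4-7/20}=N^{9/10}$.

Take two copies of the set of ideals of $\OO_L$ of norm at most $N^{9/10}$. For every $\tau$, join $\gu_\tau$ in the first copy to $\gv_\tau$ in the second. We obtain a bipartite multigraph with $V\ll N^{9/10}$ vertices.

For each ideal $\gu$ choose $g(\gu)\in L^\times$ generating the product of $\gu$ and an ideal from a fixed finite set. By the unit theorem,
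$$
\xi_\tau=\gamma_\tau\,g(\gu_\tau)\,g(\gv_\tau)\,b_\tau^\ell,
$$
where $b_\tau\in L^\times$ and $\gamma_\tau$ lies in a fixed finite set.

Write $\xi_\tau=\xi+h_\tau$, where $\xi=\xi_x$ and $h_\tau=D(\tau-x)\in\OO_K$, so that $\|h_\tau\|\le DB$. Call an embedding $\sigma$ of $L$ \textsl{large} if $|\sigma(\xi)|\ge2DB$. For each large $\sigma$, fix once and for all $\ell$-th roots of the numbers $\sigma(\xi/\gamma)$ and $\sigma(g(\gu))$. Then
$$
\sigma(b_\tau)=\zeta_{\sigma,\tau}\,
\frac{\sigma(\xi/\gamma_\tau)^{1/\ell}}{\sigma(g(\gu_\tau))^{1/\ell}\,\sigma(g(\gv_\tau))^{1/\ell}}
\Bigl(1+\frac{\sigma(h_\tau)}{\sigma(\xi)}\Bigr)^{1/\ell},
$$
where $\zeta_{\sigma,\tau}^\ell=1$ and the last factor is given by the binomial series. Color the edge $\tau$ with $\bigl(\gamma_\tau,(\zeta_{\sigma,\tau})_\sigma\bigr)$. There are $O(1)$ colors.

We shall show that no cycle of length at most $20$ is monochromatic, double edges counting as cycles of length $2$. This proves the proposition. Indeed, a color class with $E\ge2V$ edges has a subgraph of minimal degree at least $E/V$. The paths of length $10$ from a given vertex of this subgraph have distinct endpoints. Hence $(E/V-1)^{10}\le V$, and $E\ll V^{11/10}\ll N^{99/100}$.

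\subsubsection*{Runge's method}

Suppose that $\tau_1,\tau_1',\dots,\tau_j,\tau_j'$ are the successive edges of a monochromatic cycle, where $1\le j\le10$. Write $h_i,h_i',b_i,b_i'$ for the corresponding quantities. The $2j$ numbers $h_i,h_i'$ are distinct. Put
$$
\Phi(Z)=\prod_{i=1}^j(Z+h_i)(Z+h_i')^{\ell-1},\qquad
z=\prod_{i=1}^j\frac{b_i}{b_i'}(\xi+h_i').
$$
Every vertex of the cycle lies on one primed and one unprimed edge. So in $\prod b_i/b_i'$ the factors coming from the vertices cancel, as do those coming from the color. It follows that $z^\ell=\Phi(\xi)$, whence $z\in\OO_L$, and that for every large $\sigma$
\begin{equation}\label{ebranch}
\sigma(z)=\sigma(\xi)^j\prod_{i=1}^j\Bigl(1+\frac{\sigma(h_i)}{\sigma(\xi)}\Bigr)^{1/\ell}\Bigl(1+\frac{\sigma(h_i')}{\sigma(\xi)}\Bigr)^{1-1/\ell}.
\end{equation}

Expand formally
$$
Z^j\prod_{i=1}^j(1+h_i/Z)^{1/\ell}(1+h_i'/Z)^{1-1/\ell}=\sum_{m\ge0}c_mZ^{j-m}.
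$$
Then $\ell^{2m}c_m\in\OO_K$ and $\|c_m\|\le\binom{m+2j-1}m(DB)^m$. Let $\Psi(Z)=\sum_{m\le j}c_mZ^{j-m}$, and put
$$
w=\ell^{2j}\bigl(z-\Psi(\xi)\bigr)\in\OO_L.
$$
If $\sigma$ is large, then $\sigma(w)\ll B^{j+1}/|\sigma(\xi)|\ll B^j$ by~\eqref{ebranch}. If $\sigma$ is not large, then $\sigma(w)\ll B^j$ trivially. Some $\sigma$ satisfies $|\sigma(\xi)|\gg\|x\|\ge B^C$. Thus
$$
|\norm w|\ll B^{jde+1-C}\le B^{-1},
$$
and $w=0$.

So $\xi$ is a root of $\ell^{2j\ell}(\Phi-\Psi^\ell)\in\OO_K[Z]$. This polynomial is non-zero, because $\Phi$ has a simple root. Its coefficients have size $O(B^{j\ell})$. Its leading coefficient is a non-zero integer of $K$, so all conjugates of that coefficient are $\gg B^{-j\ell(d-1)}$. Hence its roots have size $O(B^{j\ell d})$. We obtain $\|x\|\ll B^{10d\ell}$, contradicting $\|x\|\ge B^C$. \qed

\section{From Primes to Fields}\label{sfields}

\subsection{Inertia in the Fibers}

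Let $K'\supset K$ be a number field which contains the finite critical values of $t$, and over which the Galois closure of $K'(X)/K'(t)$ is regular. Its Galois group $G$ is the geometric monodromy group, a transitive subgroup of $S_n$. For a finite critical value $\alpha$, let $g_\alpha\in G$ generate an inertia group above $\alpha$. Let $\ell_\alpha\ge2$ be its order and $G_\alpha$ its normal closure. By Riemann's Existence Theorem we may choose the $g_\alpha$ so that they generate $G$.

Call $\tau\in\OO_K$ \textsl{good} if it is not critical and $\Gamma=\mathrm{Gal}(\bar K/K')$ acts on $t^{-1}(\tau)$ through the whole of $G$. The other $\tau$ form a thin subset of $K$ \cite[Chapter~9]{Se97}. By Cohen's theorem \cite[Chapter~13]{Se97},
\begin{equation}\label{ethin}
\text{all but $O(N^{1/2}\log N)$ elements of $\BB$ are good.}
\end{equation}
This is uniform in $x$, since the large sieve, from which it is deduced, is invariant under translation.

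We use Beckmann's theorem \cite[Proposition~4.2]{Be91}, in the form given in \cite[Section~2.2.3]{Le16}; see also Gillibert's appendix to~\cite{Bi16}.

\begin{theorem}[Beckmann]\label{tbeck}
For all but finitely many primes $\gq$ of $K'$, the following holds for every good $\tau$. If $\ord_\gq(\tau-\alpha)=0$ for all finite critical values $\alpha$, then $\gq$ is unramified in $K'(t^{-1}(\tau))$. If $\ord_\gq(\tau-\alpha)=i>0$, then the inertia groups above $\gq$ in this field are conjugate in $G$ to $\langle g_\alpha^i\rangle$.
\end{theorem}

Call a prime of $K$ \textsl{exceptional} if it ramifies in $K'$, or if some prime of $K'$ above it is excluded in Theorem~\ref{tbeck} or divides the denominator of a critical value.

\begin{lemma}\label{lcrit}
Fix $\kappa>0$. Let $\TT\subset\BB$ be a set of good elements $\tau$, each satisfying one of the following conditions.
\begin{enumerate}
\item[(a)] For some finite critical value $\alpha$ and some prime $\gP$ of $K(\alpha)$ with $\norm\gP>\kappa N$, we have $\ell_\alpha\nmid\ord_\gP(\tau-\alpha)$.
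\item[(b)] For some distinct critical values $\alpha,\beta\in K$ with $[G_\alpha,G_\beta]\ne1$ and some primes $\gp_1,\gp_2$ of $K$ of norm greater than $N^{1/2}$, we have $\ord_{\gp_1}(\tau-\alpha)=\ord_{\gp_2}(\tau-\beta)=1$.
\end{enumerate}
Then $\log\DD(x,B)\gg_\kappa|\TT|$ for large $B$.
\end{lemma}

\begin{proof}
Since $B$ is large, no exceptional primes are involved, and $\gp_1\ne\gp_2$ in~(b). For a prime $\gq$ of $K'$, let $I_\gq$ be the closed normal subgroup of $\Gamma$ generated by the inertia groups above $\gq$. If $\gq$ lies above a non-exceptional prime $\gp$ of $K$, then by Theorem~\ref{tbeck} the good $\tau'$ on whose fibers $I_\gq$ acts non-trivially lie in $O(1)$ classes modulo $\gp$.

In case~(a) put $J_\tau=I_\gq$, where $\gq\mid\gP$. In case~(b) put $J_\tau=I_{\gq_1}\cap I_{\gq_2}$, where $\gq_i\mid\gp_i$. By~\eqref{edegone} and Lemma~\ref{lcount}(1), the group $J_\tau$ acts non-trivially on at most $M=O_\kappa(1)$ fibers over good elements of $\BB$.

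On the other hand, $J_\tau$ acts non-trivially on $t^{-1}(\tau)$. In case~(a) this is Theorem~\ref{tbeck}. In case~(b), $J_\tau$ contains $[I_{\gq_1},I_{\gq_2}]$, whose image in $G$ is $[G_\alpha,G_\beta]$. A non-trivial normal subgroup of a transitive permutation group has no fixed point, so $J_\tau$ moves $P_\tau$.

For distinct $\tau,\tau'\in\TT$, draw an arrow $\tau\to\tau'$ if $J_\tau$ acts non-trivially on $t^{-1}(\tau')$. All out-degrees are at most $M$, so every subgraph has a vertex of total degree at most $2M$. Hence some $\TT'\subset\TT$ with $|\TT'|\ge|\TT|/(2M+1)$ spans no arrow. For $\tau\in\TT'$ the group $J_\tau$ moves $P_\tau$ and fixes $P_{\tau'}$ for all other $\tau'\in\TT'$. Therefore
$$
\DD(x,B)\ge[K'(P_\tau:\tau\in\TT'):K']\ge2^{|\TT'|}.\qedhere
$$
\end{proof}

\subsection{Proof of Theorem~\ref{tmain}}

The bound $\log\DD\le|\BB|\log n$ is trivial. Since $n\ge2$, there is a finite critical value $\alpha$; we choose it outside $K$ if possible. Theorem~\ref{tsyl} with $\ell=\ell_\alpha$, together with~\eqref{ethin} and Lemma~\ref{lcrit}(a), gives $\log\DD\gg N$ if $\alpha\notin K$, and $\log\DD\gg\lambda(x,B)N$ in any case. This proves the theorem unless all finite critical values lie in $K$ and $\Lambda\le\frac1{10}\log B$, which we now assume.

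Suppose that $t$ is not a Kummer cover. Then $G$ is not abelian, so two of its generators $g_\alpha,g_\beta$ do not commute. Apply the last assertion of Proposition~\ref{pcentral} to both $\alpha$ and $\beta$. At least $0.14|\BB|$ elements of $\BB$ satisfy condition~(b) of Lemma~\ref{lcrit}, and so $\log\DD\gg N$.

Suppose that $t$ is a Kummer cover. Only the upper bound remains. By Kummer theory, $\bar K(X)$ is contained in the field generated over $\bar K(t)$ by the functions $(t-\alpha)^{1/n}$, where $\alpha$ runs through the finite critical values. Hence there is a fixed number field $K''$, containing the $n$-th roots of unity, such that every $P_\tau$ is defined over the extension of $K''$ generated by the numbers $(\tau-\alpha)^{1/n}$.

Let $S$ be the set of primes of $K$ occurring in the non-zero numbers $\tau-\alpha$ with $\tau\in\BB$. These numbers are $S$-units, so $\log\DD\ll1+|S|$. There are $O(N/\log N)$ primes of norm at most $N$. By Proposition~\ref{pcentral} with $\kappa=1$, the set $S$ contains $O(N(1+\Lambda)/\log N)$ others. Thus $\log\DD\ll\lambda(x,B)N$. \qed

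\subsection{Proof of Theorem~\ref{tweak}}

The number of distinct fields is at least $\log\DD/\log n$. By Theorem~\ref{tmain} we may therefore assume that $t$ is a Kummer cover and that $\Lambda\le\frac1{10}\log B$. If $\tau,\tau'$ are good and $K(P_\tau)=K(P_{\tau'})$, then the fields $K'(t^{-1}(\tau))$ and $K'(t^{-1}(\tau'))$ coincide, and so have the same ramified primes. It suffices to find $\gg N$ good $\tau\in\BB$ for which this happens for only $O(1)$ good $\tau'\in\BB$.

Suppose that there are two finite critical values $\alpha\ne\beta$. As above, for $\gg N$ good $\tau$ there are primes $\gp_1\ne\gp_2$ of norm greater than $N^{1/2}$ dividing $\tau-\alpha$ and $\tau-\beta$, respectively, exactly once. By Theorem~\ref{tbeck}, $\tau'$ lies in one of $O(1)$ classes modulo $\gp_1\gp_2$. This leaves $O(1)$ possibilities.

Suppose that $\alpha$ is the only finite critical value. For every $\tau\in\BB$ we have $\log\norm\gr_\tau\le\log N+\Lambda+O(1)$. By~\eqref{erad} it follows that $\norm\gr_\tau\gg N$ for at least half of the $\tau\in\BB$. For good $\tau$ of this kind, Theorem~\ref{tbeck} shows that every non-exceptional prime factor of $\gr_\tau$ divides $\tau'-\alpha$. Thus $\tau'\equiv\tau$ modulo an ideal of norm $\gg N$, which again leaves $O(1)$ possibilities. \qed

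{\footnotesize
\begin{thebibliography}{99}

\bibitem{BS93} R.~Balasubramanian, T.~N.~Shorey, Squares in products from a block of consecutive integers, \textit{Acta Arith.} \textbf{65} (1993), 213--220.

\bibitem{Be91} S.~Beckmann, On extensions of number fields obtained by specializing branched coverings, \textit{J. Reine Angew. Math.} \textbf{419} (1991), 27--53.

\bibitem{Bi16} Yu.~Bilu, Counting number fields in fibers (with an appendix by J.~Gillibert), arXiv:1606.02341.

\bibitem{BL16} Yu.~Bilu, F.~Luca, Diversity in parametric families of number fields, arXiv:1607.00904.

\bibitem{BL16a} Yu.~Bilu, F.~Luca, Number fields in fibers: the geometrically abelian case with rational critical values, arXiv:1606.09164.

\bibitem{BP89} E.~Bombieri, J.~Pila, The number of integral points on arcs and ovals, \textit{Duke Math. J.} \textbf{59} (1989), 337--357.

\bibitem{CZ03} P.~Corvaja, U.~Zannier, On the number of integral points on algebraic curves, \textit{J. Reine Angew. Math.} \textbf{565} (2003), 27--42.

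\bibitem{DZ94} R.~Dvornicich, U.~Zannier, Fields containing values of algebraic functions, \textit{Ann. Scuola Norm. Sup. Pisa} (4) \textbf{21} (1994), 421--443.

\bibitem{DZ95} R.~Dvornicich, U.~Zannier, Fields containing values of algebraic functions II (On a conjecture of Schinzel), \textit{Acta Arith.} \textbf{72} (1995), 201--210.

\bibitem{Er55} P.~Erd\H os, On the product of consecutive integers III, \textit{Indag. Math.} \textbf{17} (1955), 85--90.

\bibitem{ES75} P.~Erd\H os, J.~L.~Selfridge, The product of consecutive integers is never a power, \textit{Illinois J. Math.} \textbf{19} (1975), 292--301.

\bibitem{FT96} M.~Filaseta, O.~Trifonov, The distribution of fractional parts with applications to gap results in number theory, \textit{Proc. London Math. Soc.} (3) \textbf{73} (1996), 241--278.

\bibitem{HO17} H.~Hasson, A.~Obus, The $abc$ conjecture implies the weak diversity conjecture, arXiv:1706.05782.

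\bibitem{HB12} D.~R.~Heath-Brown, Square-free values of $n^2+1$, \textit{Acta Arith.} \textbf{155} (2012), 1--13.

\bibitem{Le16} F.~Legrand, Specialization results and ramification conditions, \textit{Israel J. Math.} \textbf{214} (2016), 621--650; arXiv:1310.2189.

\bibitem{MSSX26} M.~Munsch, I.~Shparlinski, Y.-C.~Sun, Y.~Xiao, Square products, moments of quadratic character sums and random multiplicative functions over short intervals, arXiv:2604.23661.

\bibitem{OA26} OpenAI, Squarefree values of quartics and power-free values of polynomials, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{Pr26} K.~Pratt, Perfect powers with small exponents from products of terms in progression, arXiv:2611.33008.

\bibitem{Re15} T.~Reuss, Power-free values of polynomials, \textit{Bull. London Math. Soc.} \textbf{47} (2015), 270--284.

\bibitem{Se97} J.-P.~Serre, \textit{Lectures on the Mordell--Weil Theorem}, 3rd ed., Vieweg, 1997.

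\bibitem{AP26} A conjecture of Erd\H os on products of terms in arithmetic progression, preprint, arXiv:2612.26206.

\end{thebibliography}
}

\end{document}
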